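\documentclass[11pt,fleqn]{article}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\Ho}{\mathsf{Ho}}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Dcoh}{\mathrm{D}^{\mathrm b}_{\mathrm{coh}}}
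\newcommand{\El}{\mathrm{El}}
\newcommand{\define}[1]{\textbf{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Global holomorphic resolutions for\\coherent analytic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A coherent analytic sheaf need not have a resolution by holomorphic vector bundles, even on a compact Kähler manifold. We show that finiteness of rank is the only obstacle: on an arbitrary complex manifold of dimension $n$, compact or not, every coherent sheaf has a global resolution of length at most $n$ by holomorphic Hilbert bundles. More precisely, the bounded coherent derived category is equivalent to the derived category of holomorphic Fredholm complexes. The proof makes flat superconnections strict, by solving for their closed sections on infinite-sheeted branched coverings of the manifold by the unit ball.
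\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{History and motivation}

On a projective manifold, one studies a coherent sheaf by resolving it by vector bundles. This is still possible on compact complex surfaces \cite{Sch82}. In higher dimension it fails: Voisin \cite{Voi02} showed that the ideal sheaf of a point on a general complex torus of dimension at least three has no such resolution.

Much of the theory of coherent analytic sheaves has been built in order to do without these resolutions. Atiyah and Hirzebruch \cite{AH62} used real-analytic bundles, and so gave up holomorphy. The twisting cochains of Toledo and Tong \cite{TT78} are holomorphic, but glue only up to homotopy. Green \cite{Gre80} turned them into strict complexes on the Čech nerve, and Hosgood \cite{HosI,HosII} developed the homotopy theory and the Chern--Weil theory of those complexes. The flat superconnections of Block \cite{Blo10}, on which the Riemann--Roch theorem of Bismut, Shen, and Wei \cite{BSW23} rests, live on the manifold itself, but their terms are holomorphic only up to homotopy.

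There is one other thing that we could give up, namely finite rank. In topology this is harmless: the Fredholm complexes of Hilbert bundles studied by Segal \cite{Seg70} serve as well as complexes of vector bundles do. Resolutions by holomorphic Banach bundles have been studied on Stein spaces and on pseudoconvex domains by Leiterer \cite{Lei78} and by Lempert and Patyi \cite{LP07}, and locally free sheaves of infinite rank on schemes by de~Jong, Lieblich, and Shin \cite{dJLS}. On a general complex manifold, where there may be no non-constant meromorphic functions and no divisors, the difficulty is to find enough holomorphic bundles of any rank.

\subsection{Purpose and overview}

Let $X$ be any complex manifold, of dimension $n$. We prove the following.
\begin{enumerate}
\item Every coherent sheaf $\sF$ on $X$ fits into an exact sequence
\[
0\to\OO(Q^{-n})\to\cdots\to\OO(Q^{-1})\to\OO(Q^0)\to\sF\to0,
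\]
where $Q^\bullet$ is a Fredholm complex of holomorphic Hilbert bundles on $X$ (Corollary~\ref{cor:main}).
\item The category of such complexes, with quasi-isomorphisms inverted inside the category of all bounded complexes of Hilbert bundles, is equivalent to $\Dcoh(X)$ (Theorem~\ref{thm:coherent}).
\item Every flat antiholomorphic superconnection on $X$, of finite rank or with Hilbert fibres, is homotopy equivalent to a complex of holomorphic Hilbert bundles lying in the same degrees (Theorem~\ref{thm:strict}).
\end{enumerate}

Section~\ref{sec:prelim} sets up the two categories that we compare. Section~\ref{sec:ball} contains the estimates for $\db$ on the unit ball $\BB\subset\CC^n$. They show in particular that a superconnection on $\BB$ which is close to the trivial one has many closed sections.

In Section~\ref{sec:rolling} we construct holomorphic maps $\BB\to X$ which have very small derivative but are nonetheless branched coverings. The first property makes the pullback of a given superconnection close to the trivial one. The second makes a weighted direct image of $\OO_\BB$ into a Hilbert bundle on $X$. Fornæss and Stout \cite{FS82} showed that every connected complex manifold is a locally biholomorphic image of the ball, but their maps are not coverings in general, and so cannot serve here. Our maps are obtained from Cartan's development, and are related in spirit to Gromov's Lipschitz holomorphic maps into projective space \cite{Gro99}.

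Section~\ref{sec:sheaves} combines these ingredients and proves the three statements above.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a paracompact complex manifold of dimension $n\geqslant1$. We may treat its components separately, and so assume that it is second countable. Hilbert spaces are separable and may be finite-dimensional, and $H=\ell^2$. Smoothness and holomorphy of operator-valued functions always refer to the operator norm. By Kuiper's theorem \cite{Kui65}, a smooth Hilbert bundle with infinite-dimensional fibres is smoothly trivial.

\subsection{Hilbert bundles and Fredholm complexes}

\begin{definition}
A \define{holomorphic Hilbert bundle} $Q$ is a locally trivial bundle of Hilbert spaces whose transition functions are holomorphic maps into the group of invertible bounded operators. We write $\OO(Q)$ for its sheaf of holomorphic sections.

These bundles form an exact category $\Hilb(X)$, whose short exact sequences are the fibrewise exact ones.\footnote{A fibrewise surjective holomorphic map has local holomorphic right inverses, so its kernel is again a holomorphic Hilbert bundle.} A bounded complex in $\Hilb(X)$ is \define{Fredholm} if each of its fibres has finite-dimensional cohomology. We write $\Db_{\mathrm{Fred}}(X)\subset\Db(\Hilb(X))$ for the full subcategory of Fredholm complexes.
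\end{definition}

\begin{remark}\label{rem:fredholm}
The differentials of a Fredholm complex $R$ have closed range. The fibre $R_x$ is thus the sum of its cohomology and of complexes of the form $N\xrightarrow{\sim}N'$. These blocks of the differential stay invertible near $x$. By Gaussian elimination, $R$ is locally the direct sum of a holomorphic complex of finite rank and a holomorphically contractible complex. We therefore have a functor
\[
\OO\colon\Db_{\mathrm{Fred}}(X)\to\Dcoh(X),
\]
where the target is the derived category of complexes of $\OO_X$-modules with bounded coherent cohomology.
\end{remark}

\subsection{Cohesive modules}

The following is Block's definition \cite{Blo10}, except that we allow Hilbert fibres.

\begin{definition}
A \define{cohesive module} $E$ in degrees $[a,b]$ consists of smooth Hilbert bundles $E^a,\ldots,E^b$, and an operator $D$ of total degree $1$ on the sheaf $\cA(E)=\bigoplus_{q,j}\cA^{0,q}(E^j)$ of smooth forms, such that $D^2=0$ and such that, in local trivialisations,
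\[
D=\db+\delta,\qquad\delta=v_0+v_1+\cdots+v_n.
\]
Here $v_q$ is a smooth $(0,q)$-form with values in bounded operators $E^j\to E^{j+1-q}$, acting with the usual Koszul signs.

Smooth operator-valued forms make up a complex $\Hom(E,E')$, whose differential we also write as $D$. The \define{leading term} $\varphi_0$ of an element $\varphi$ is its component of form degree $0$. We obtain a dg category with shifts and cones, whose triangulated homotopy category we write as $\Ho(X)$.
\end{definition}

A bounded complex $R$ in $\Hilb(X)$ is a cohesive module with $v_q=0$ for $q\geqslant2$. We call such modules \define{strict}. The usual proof of the Dolbeault lemma works with values in a Banach space, and so $\OO(R)\to\cA(R)$ is a quasi-isomorphism.

We quote the following result. It is due to Block for compact manifolds (see also \cite{BSW23}), and to Chuang, Holstein, and Lazarev in general.

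\begin{theorem}[{\cite{Blo10}, \cite[\S8]{CHL21}}]\label{thm:block}
Let $U$ be a complex manifold. The functor $E\mapsto\cA(E)$, from the homotopy category of cohesive modules of finite rank to the derived category of $\OO_U$-modules, is fully faithful. Its essential image consists of the objects that are locally isomorphic to complexes of free modules whose ranks and degrees are bounded independently of the point.
\end{theorem}

\begin{definition}
Let $N$ be a smooth Hilbert bundle placed in degree $j$, and choose a $(0,1)$-connection $\nabla$ on it. The \define{elementary module} $\El(N)$ has $N$ in degrees $j$ and $j+1$, and
\[
D(x,y)=(\nabla x-\nabla^2y,\ x-\nabla y).
\]
It is contractible, by the homotopy $(x,y)\mapsto(y,0)$. Any linear map of graded modules $i\colon\cA(N)\to\cA(E)$ given by an operator-valued form of total degree $0$ extends uniquely to a closed morphism $\El(N)\to E$, namely $(x,y)\mapsto ix+(Di-i\nabla)y$. In particular, $\El(N)$ does not depend on $\nabla$ up to isomorphism.
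\end{definition}

\begin{lemma}\label{lem:trunc}
Let $E$ be a cohesive module in degrees $[a,b]$, with $a<b$.
\begin{enumerate}[(i)]
\item If $v_0\colon E^{b-1}\to E^b$ is fibrewise surjective, then $E\cong\El(N)\oplus E'$, with $E'$ in degrees $[a,b-1]$.
\item If $v_0\colon E^a\to E^{a+1}$ is fibrewise injective with closed range, then $E$ is homotopy equivalent to a module in degrees $[a+1,b]$.
\item If $E$ is contractible, then it is a direct sum of elementary modules.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $N\subset E^{b-1}$ be the orthogonal complement of $\ker v_0$. The inclusion extends to a closed morphism $\El(N)\to E$, whose leading term is an isomorphism onto $N\oplus E^b$. This morphism is thus a split injection of graded modules, and its cokernel $E'$ is a cohesive module in degrees $[a,b-1]$. Since $\El(N)$ is contractible, the splitting can be chosen to be closed. Statement (ii) is (i) applied to the dual module, and (iii) follows from (i) by induction.
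\end{proof}

\subsection{Regularisation}

Our morphisms will first appear as currents. The next lemma makes them smooth.

\begin{lemma}\label{lem:reg}
Let $E$ and $E'$ be cohesive modules, and let $\varphi$ be a homogeneous element of $\Hom(E,E')$ whose coefficients are only locally (Bochner) integrable. If $D\varphi$ is smooth, then there exists $\psi$, with locally integrable coefficients and of degree one less, such that $\varphi-D\psi$ is smooth.
\end{lemma}
\begin{proof}
Let $V$ be a ball that is relatively compact in a chart over which all the bundles are trivial. We first find $\psi$ on $V$, with the extra property that it is smooth wherever $\varphi$ is.

Write $D=\db+\delta$. Multiply $\delta$ and $\varphi$ by a cut-off function equal to $1$ on $V$, and regard them as defined on $\CC^n$. Now $D^2$ is multiplication by a smooth form that vanishes on $V$, and $D\varphi$ is smooth on $V$. Let $h$ be convolution with the Bochner--Martinelli kernel, cut off smoothly to a small neighbourhood of the origin. Then $S=1-\db h-h\db$ is convolution with a smooth compactly supported kernel. If the neighbourhood is small enough, then $h\delta$ has norm less than $1$ on $L^1$.

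The operator $h$ is pseudolocal, and gains one derivative on the local Hölder--Zygmund spaces of every real order, also for Banach-valued forms. By iteration, a distribution $y$ of finite order is smooth wherever $(1+h\delta)y$ is.

Define $\psi=(1+h\delta)^{-1}h\varphi$, which is thus smooth wherever $\varphi$ is. Put $\sigma=\varphi-\delta\psi$ and $r=\varphi-D\psi$. Then $\psi=h\sigma$, and so
\[
r=\sigma-\db h\sigma=S\sigma+h\db\sigma,\qquad
\db\sigma=\db r=D\varphi-D^2\psi-\delta r.
\]
It follows that $(1+h\delta)r=S\sigma+h(D\varphi-D^2\psi)$, whence $r$ is smooth on $V$.

For a smooth function $\chi$ with compact support in $V$,
\[
\varphi-D(\chi\psi)=(1-\chi)\varphi+\chi r-\db\chi\wedge\psi.
\]
This is locally integrable. It is smooth in the interior of $\{\chi=1\}$, and also wherever $\varphi$ was smooth. Repeating this step along a countable locally finite cover proves the lemma.
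\end{proof}

\section{The $\db$-equation on the ball}\label{sec:ball}

Throughout this section and the next, $C$ denotes a constant that depends only on $n$ and on the number of derivatives involved.

\subsection{Weighted estimates}

Let $\BB_r\subset\CC^n$ be the ball of radius $r$, let $\BB=\BB_1$, and let $\rho(z)=1-|z|^2$. We give $\BB$ its invariant Kähler metric
\[
|v|_z^2=\frac{|v|^2}{\rho(z)}+\frac{|\langle v,z\rangle|^2}{\rho(z)^2}.
\]
Let $\mu_a$ be the involutive automorphism of $\BB$ that exchanges $0$ and $a$. Then
\begin{equation}\label{eq:rho}
\rho(\mu_a(z))=\frac{\rho(a)\rho(z)}{|1-\langle z,a\rangle|^2}.
\end{equation}
In particular, $\rho$ is uniformly comparable to $\rho(a)$ on $\mu_a(\BB_{3/4})$.

\begin{definition}
For a form $u$ on $\BB$, and integers $k,m\geqslant0$, set
\[
|u|_k(a)=\|\mu_a^*u\|_{C^{k,1/2}(\BB_{1/2})},\qquad
\|u\|_{k,m}=\sup_{a\in\BB}\rho(a)^m|u|_k(a).
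\]
We write $\Lambda^k_m$ for the space of forms with $\|u\|_{k,m}<\infty$, and omit $m$ when it is $0$. A bounded linear map between two such spaces is \define{tame} if its restriction to bounded sets is continuous for locally uniform convergence.
\end{definition}

Closed balls in $\Lambda^k_m$ are compact for locally uniform convergence, and on them this is the same as local $C^k$ convergence. Every bounded operator between these spaces extends, with a comparable bound, to forms with values in the operators between two Hilbert spaces: we apply it to matrix coefficients.

Let $\db^*_m$ be the adjoint of $\db$ for the measure $\rho^{2m}\,d\!\vol$, and let $\Box_m=\db\db^*_m+\db^*_m\db$.

\begin{lemma}\label{lem:green}
There exist positive integers $m$ and $\lambda$, depending only on $n$, such that the following are isomorphisms with tame inverses, for all $k$:
\begin{enumerate}[(i)]
\item $\Box_m\colon\Lambda^{k+2}_m\to\Lambda^k_m$, on $(0,q)$-forms with $q\geqslant1$;
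\item $\lambda+\Box_0\colon\Lambda^{k+2}\to\Lambda^k$, on $(0,q)$-forms with $q\geqslant0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the argument of Combes and Thomas \cite{CT73}. Write $L$ for either operator, and use the corresponding $L^2$ norm. Volume in $\BB$ grows exponentially, so we can fix $\kappa$ such that $e^{-2\kappa\dist(\cdot,0)}$ is integrable. We have $\langle Lu,u\rangle\geqslant M\|u\|^2$, where $M$ is as large as we please: in case (i) by the Bochner--Kodaira inequality, taking $m$ large, and in case (ii) by taking $\lambda$ large. For a bounded $\kappa$-Lipschitz function $\psi$,
\[
\operatorname{Re}\langle e^\psi Le^{-\psi}w,w\rangle
=\langle Lw,w\rangle-\big\|\,|\db\psi|\,w\big\|^2\geqslant\|w\|^2
\]
in the sense of quadratic forms, once $M$ is large. Thus $\|e^\psi L^{-1}v\|\leqslant\|e^\psi v\|$ for $v\in L^2$. By monotone convergence, this also holds for $\psi=-\kappa\dist(\cdot,a)$.

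If $v$ lies in the target space in (i) or (ii), then $\|e^{-\kappa\dist(\cdot,a)}v\|$ is bounded independently of $a$. Truncating $v$ to compact sets and passing to the limit, we find $u$ with $Lu=v$ whose $L^2$ norms on the sets $\mu_a(\BB_{3/4})$ are uniformly bounded. By \eqref{eq:rho}, the operator $\Box_m$ commutes with
\[
u\longmapsto\rho(a)^m(1-\langle z,a\rangle)^{-2m}\mu_a^*u,
\]
and $\Box_0$ commutes with $\mu_a^*$. The interior Schauder estimate on $\BB_{1/2}\subset\BB_{3/4}$ therefore gives the required bound on $u$.

If $u$ lies in the source space and $Lu=0$, then we pair this equation with $e^{2\psi}u$, for $\psi=-\kappa\dist(\cdot,0)$. All the integrands are integrable and the metric is complete, so we may integrate by parts, and the inequality above gives $u=0$. Finally, injectivity and the compactness of closed balls imply that $L^{-1}$ is tame.
\end{proof}

We fix $m$ and $\lambda$ from now on. The operator $K=\db^*_m\Box_m^{-1}\colon\Lambda^k_m\to\Lambda^{k+1}_m$ satisfies
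\begin{equation}\label{eq:homotopy}
u=\db Ku+K\db u
\end{equation}
for all $(0,q)$-forms $u\in\Lambda^1_m$ with $q\geqslant1$, since $\db$ commutes with $\Box_m$.

\begin{lemma}\label{lem:sections}
There exists $\eps_1>0$, depending only on $n$, with the following property. Let $E$ be a cohesive module on $\BB$ in degrees $\leqslant0$, with trivial underlying bundles, such that $D=\db+\delta$ with $\|\delta\|_2\leqslant\eps_1$. Then there is a smooth form
\[
s=\sum_qs_q,\qquad s_q\in\cA^{0,q}\big(\BB,\Hom(E^0,E^{-q})\big),
\]
such that $(\db+\delta)s=0$, $\|s\|_{2,m}\leqslant C$, and $s_0(0)$ is invertible.
\end{lemma}
\begin{proof}
Since $E$ vanishes in positive degrees, every component of an element of positive total degree has positive form degree. So $K$ and \eqref{eq:homotopy} apply to such elements. The operator $K\delta$ has norm at most $C\eps_1$ on both $\Lambda^1_m$ and $\Lambda^2_m$. For small $\eps_1$ we can thus solve
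\[
s=\mathrm{id}_{E^0}-K\delta s,
\]
and $\|s-\mathrm{id}_{E^0}\|_{2,m}\leqslant C\eps_1$. In particular $s_0(0)$ is invertible. Let $r=(\db+\delta)s$, so that $\db r=-\delta r$. By \eqref{eq:homotopy},
\[
r=\delta s-\db K\delta s=K\db(\delta s)=K\db r=-K\delta r,
\]
and so $r=0$. Lastly, $s=\mathrm{id}_{E^0}-\db^*_my$ with $\Box_my=\delta s$, so $s$ is smooth by elliptic regularity.
\end{proof}

\begin{remark}\label{rem:KM}
This contains the Koszul--Malgrange theorem for Hilbert bundles: a cohesive module concentrated in one degree is strict. Indeed, the lemma applies to its pullback along the inclusion of a small enough coordinate ball, rescaled to $\BB$, and $s$ is then a local trivialisation in which $D=\db$.
\end{remark}

\subsection{Removing the weight}

For the non-linear problem in Section~\ref{sec:rolling} we need estimates without a weight. We obtain them by integrating along the dilations $\tau_s(z)=sz$, for $0<s\leqslant1$. Note that $\rho(sa)$ is uniformly comparable to $\rho(a)+1-s$.

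\begin{lemma}\label{lem:dilation}
Pullback along any holomorphic map $\BB\to\BB$ has norm at most $C$ on $\Lambda^k$. If $u$ is a form of positive degree, then
\[
|\tau_s^*u|_k(a)\leqslant C\,s\left(\frac{\rho(a)}{\rho(sa)}\right)^{1/2}|u|_k(sa).
\]
\end{lemma}
\begin{proof}
If $g\colon\BB\to\BB$ is holomorphic, then $\mu_{g(a)}\circ g\circ\mu_a$ fixes $0$. It preserves every $\BB_r$, by the Schwarz lemma, and its derivatives on $\BB_{1/2}$ are bounded, by the Cauchy estimates. This gives the first claim.

By the formula for the metric, the derivative of $\tau_s$ at $z$ has norm at most $s(\rho(z)/\rho(sz))^{1/2}$. For $g=\tau_s$, the first derivative of the composite above is thus at most $Cs(\rho(a)/\rho(sa))^{1/2}$ on $\BB_{3/4}$. The Cauchy estimates give the same bound for its higher derivatives on $\BB_{1/2}$. The pullback of a form of positive degree contains at least one such derivative as a factor.
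\end{proof}

Let $Z$ be the real Euler vector field, which generates the dilations. It is the real part of a holomorphic field of length at most $C/\rho$, so all its derivatives in the chart $\mu_a$ are bounded by $C/\rho(a)$.

\begin{corollary}\label{cor:poincare}
The Poincaré operator $Pu=\int_0^1\tau_s^*(\iota_Zu)\,ds/s$, from $2$-forms to $1$-forms, satisfies $\|Pu\|_k\leqslant C\|u\|_k$.
\end{corollary}
\begin{proof}
Use Lemma~\ref{lem:dilation}, and the bound $\int_0^1\rho^{1/2}(\rho+1-s)^{-3/2}\,ds\leqslant2$.
\end{proof}

This is the familiar fact that bounded closed forms have bounded primitives in negative curvature \cite{Gro91}. The following is its counterpart for $\db$.

\begin{lemma}\label{lem:bloch}
There is a linear map $A$, from $(0,1)$-forms in $\Lambda^2$ to functions, such that $dA\colon\Lambda^2\to\Lambda^2$ is bounded and tame, and
\[
\|\eta-\db A\eta\|_2\leqslant C\|\db\eta\|_1.
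\]
\end{lemma}
\begin{proof}
The operator $\mathcal N=1+\mathcal L_Z$ maps $\Lambda^{k+1}_j$ to $\Lambda^k_{j+1}$ for every $j$. Since $\frac{d}{ds}(s\tau_s^*u)=\tau_s^*\mathcal Nu$, a left inverse of $\mathcal N^m$ is
\[
Iu=\frac1{(m-1)!}\int_0^1\big(\log(1/s)\big)^{m-1}\tau_s^*u\,ds.
\]
Both $\mathcal N$ and $I$ commute with $d$ and $\db$. On forms of positive degree, $I$ is bounded from $\Lambda^k_m$ to $\Lambda^k$. This follows from Lemma~\ref{lem:dilation}, because $s(\log(1/s))^{m-1}\leqslant C(1-s)^{m-1}$ and
\[
\int_0^1(1-s)^{m-1}\rho^{1/2}(\rho+1-s)^{-m-1/2}\,ds\leqslant2.
\]
Let $K'=IK\mathcal N^m$. On $(0,1)$-forms, $dK'=I\,dK\mathcal N^m$ is bounded from $\Lambda^{k+m}$ to $\Lambda^k$. On $(0,2)$-forms, $K'$ is bounded from $\Lambda^{k+m}$ to $\Lambda^{k+1}$. By \eqref{eq:homotopy}, we have $\eta=\db K'\eta+K'\db\eta$ for $(0,1)$-forms $\eta\in\Lambda^{m+1}$.

To make up for the loss of derivatives, let
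\[
S=\lambda^m(\lambda+\Box_0)^{-m},\qquad
h=\db_0^*\sum_{j=0}^{m-1}\lambda^j(\lambda+\Box_0)^{-j-1}.
\]
Then $S\colon\Lambda^k\to\Lambda^{k+2m}$ commutes with $\db$, the operator $h$ maps $\Lambda^k$ to $\Lambda^{k+1}$, and $1-S=\db h+h\db$. Define $A=h+K'S$. Then $dA$ is bounded on $\Lambda^2$, and
\[
\eta-\db A\eta=h\db\eta+K'S\db\eta,
\]
which gives the estimate. The differential operators, the inverses from Lemma~\ref{lem:green}, and $I$ are all tame, and so $dA$ is too.
\end{proof}

\section{Rolling the ball onto a manifold}\label{sec:rolling}

\subsection{Uniform metrics}

\begin{definition}
A Hermitian metric on $X$ is \define{uniform} if every $x\in X$ is the centre of a holomorphic chart onto $\BB$ in which the matrix of the metric is the identity at $0$, and is within $1/2$ of the identity in the Euclidean $C^5$ norm. We fix one such chart for every $x$, and call these the \define{uniform charts}.
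\end{definition}

A uniform metric is complete. The torsion and curvature of its Chern connection, and their covariant derivatives of order at most $3$, are bounded by $C$.

\begin{lemma}\label{lem:metric}
Given finitely many smooth forms of positive degree on $X$, with values in a Banach space, there is a uniform metric in whose uniform charts they all have $C^3$ norm at most $1$.
\end{lemma}
\begin{proof}
Fix a Hermitian metric $g_0$ and a locally finite atlas of relatively compact charts, together with a shrinking of it. For each $x$, take a chart whose shrinking contains $x$, and change it affinely into coordinates $y_x$ that are centred and orthonormal at $x$. There is a positive continuous function $r_0\leqslant1$ such that, for each constant $r\leqslant r_0(x)$, the following holds. The coordinates $y_x/r$ cover $\BB$; in them, $r^{-2}g_0$ is within $1/10$ of the identity in $C^5$; and in them, the given forms have $C^3$ norm at most $1$.

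Now let $r=\sum_ic_i\chi_i$, where $(\chi_i)$ is a locally finite partition of unity with compact supports. If the constants $c_i>0$ are small enough, then $r\leqslant r_0$, and the derivatives of $r$ of orders $1$ to $5$ in the coordinates $y_x$ are as small as we like on $\{|y_x|\leqslant r_0(x)\}$, for all $x$. The function $r/r(x)$ is then $C^5$-close to $1$ in the coordinates $y_x/r(x)$. The metric $r^{-2}g_0$ is as required.
\end{proof}

\subsection{The flat model}

We use one fact about lattices: for every $n$, there is a compact manifold $\BB/\Gamma$ whose Albanese map is an immersion. Indeed, Kazhdan \cite{Kaz77} constructed cocompact arithmetic lattices with positive first Betti number, and Eyssidieux \cite{Eys18} showed that any such lattice has a subgroup of finite index for which the Albanese map is an immersion (see also \cite[\S3.1]{LIP24}).

\begin{lemma}\label{lem:model}
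There exist a holomorphic map $\Phi\colon\BB\to\CC^n$ and a constant $c>0$ such that $\|d\Phi\|_2\leqslant1$, the derivative $d\Phi(0)$ is invertible, and for every $a\in\BB$ there is some $r\in(0,1/4)$ with
\[
|\Phi(\mu_a(z))-\Phi(a)|\geqslant c\qquad\text{whenever }|z|=r.
\]
\end{lemma}
\begin{proof}
The Albanese map lifts to a holomorphic map $\Psi\colon\BB\to\CC^g$ that has discrete fibres and $\Gamma$-invariant differential. We claim that, if $g>n$, then its composite with $\CC^g\to\CC^g/\CC v$ has discrete fibres for almost all $v$.

Since $\Psi$ is locally a finite map, $\BB$ is covered by countably many open sets, each of which is mapped into a hypersurface $\{F=0\}$ of some domain $\Omega\subset\CC^g$. If the composite has a non-discrete fibre, then one of these hypersurfaces contains an open piece of a line of direction $v$. So consider the analytic set
\[
\{(y,v)\in\Omega\times\CC^g\mid F(y+tv)=0\text{ for all small }t\}.
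\]
If its projection to the second factor had positive measure, then Sard's theorem would give a local holomorphic section $y(v)$. For a general small $t$, the map $v\mapsto y(v)+tv$ has non-zero Jacobian, and so $F$ would vanish identically. This proves the claim.

By induction we obtain $\Phi\colon\BB\to\CC^n$, with discrete fibres and $\Gamma$-invariant differential. For each $a$, some sphere $\mu_a(\partial\BB_r)$ with $0<r<1/4$ misses the fibre through $a$, and the same $r$ works for nearby points. Cocompactness of $\Gamma$ gives a uniform $c$, and also shows that $\|d\Phi\|_2<\infty$. It remains only to move the origin to a regular point of $\Phi$, and to rescale.
\end{proof}

We fix $\Phi$ and $c$ once and for all.

\subsection{Holomorphic development}

Give $X$ a uniform metric, and let $\pi\colon\mathrm{Fr}\to X$ be its bundle of unitary frames. The solder form $\theta$ and the Chern connection form $\omega$ make up a parallelism $\Theta=(\theta,\omega)$ on $\mathrm{Fr}$, with values in $\CC^n\oplus\mathfrak u(n)$. The structure equations read
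\[
d\Theta=\Sigma(\Theta,\Theta),
\]
where the function $\Sigma$, and its derivatives of order at most $3$ with respect to the parallelism, are bounded by $C$. The first of these equations is
\begin{equation}\label{eq:structure}
d\theta=-\omega\wedge\theta+T(\theta,\theta),
\end{equation}
where the torsion $T$ is \emph{complex} bilinear. This is where the integrability of the complex structure enters.

\begin{definition}
Fix $p_0\in\mathrm{Fr}$. The \define{development} of a $C^3$ map $U\colon\BB\to\CC^n$ is the map $p\colon\BB\to\mathrm{Fr}$ defined along rays by
\[
p(0)=p_0,\qquad\Theta\Big(\frac{d}{ds}p(sz)\Big)=\Big(\frac{d}{ds}U(sz),\,0\Big).
\]
It exists because the metric is complete. It is of class $C^2$, and the map $U\mapsto p$ is continuous from local $C^3$ convergence to local $C^2$ convergence.
\end{definition}

\begin{lemma}\label{lem:development}
If $\|dU\|_2\leqslant t$, and $t$ is smaller than a constant depending only on $n$, then $\|p^*\Theta-(dU,0)\|_2\leqslant Ct^2$.
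\end{lemma}
\begin{proof}
Let $\alpha=p^*\Theta$. The form $\alpha-(dU,0)$ vanishes on $Z$, so the Poincaré homotopy formula gives
\begin{equation}\label{eq:integral}
\alpha=(dU,0)+P\big(\Sigma(p)(\alpha,\alpha)\big).
\end{equation}
If $\|\alpha\|_2\leqslant1$, then $\|\Sigma(p)\|_2\leqslant C$ by the chain rule, and the last term has norm at most $C\|\alpha\|_2^2$ by Corollary~\ref{cor:poincare}. It thus suffices to show that $\|\alpha\|_2\leqslant Ct$.

Suppose first that $U$ is smooth. The function $N(r)=\|\tau_r^*\alpha\|_2$ is finite and continuous on $[0,1)$, and vanishes at $0$, because the Euclidean $C^3$ norm on $\overline\BB$ dominates $\|\cdot\|_2$. The development of $U\circ\tau_r$ is $p\circ\tau_r$. By \eqref{eq:integral} and Lemma~\ref{lem:dilation}, we have $N(r)\leqslant Ct+CN(r)^2$ whenever $N(r)\leqslant1$. For small $t$, continuity forces $N(r)\leqslant2Ct$ for all $r$, and we let $r$ tend to $1$.

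In general, we approximate $U$ locally in $C^3$ by the smooth maps $z\mapsto\int U(rz+w)\chi_r(w)\,dw$, where $\chi_r$ is a mollifier supported in $\BB_{(1-r)/2}$ and $r\to1$. By Lemma~\ref{lem:dilation}, their differentials have norm at most $Ct$ in $\Lambda^2$. The bound on $\alpha$ passes to the limit.
\end{proof}

\begin{theorem}\label{thm:cover}
There exists $\eps_0>0$, depending only on $n$, with the following property. For every $\eps\in(0,\eps_0]$ and every $x\in X$, there is a holomorphic map $f\colon\BB\to X$ such that
\begin{enumerate}[(i)]
\item $f(0)=x$, and $df(0)$ is invertible;
\item $f$ is $C\eps$-Lipschitz;
\item if $V\subset X$ is a connected open set of diameter less than $c\eps/3$, and $W$ is a component of $f^{-1}(V)$, then $W\subset\mu_a(\BB_{1/4})$ for every $a\in W$, and $f\colon W\to V$ is a finite map.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $p_0$ above $x$. Let $\mathcal K$ be the set of exact $\CC^n$-valued forms $dU$ with $\|dU\|_2\leqslant2\eps$. It is convex, and compact for locally uniform convergence. For $dU\in\mathcal K$ with development $p$, put $\beta=p^*\theta-dU$, so that $\|\beta\|_2\leqslant C\eps^2$. By Lemma~\ref{lem:bloch}, for small $\eps$ the assignment
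\[
dU\longmapsto\eps\,d\Phi-dA\beta^{0,1}
\]
is a continuous map from $\mathcal K$ to itself. By the Schauder--Tychonoff theorem it has a fixed point. The development $p$ of this fixed point satisfies
\begin{equation}\label{eq:close}
\|p^*\theta-\eps\,d\Phi\|_2+\|p^*\omega\|_2\leqslant C\eps^2.
\end{equation}

We claim that $f=\pi\circ p$ is holomorphic, that is, that $\eta=(p^*\theta)^{0,1}$ vanishes. Since $\Phi$ is holomorphic,
\[
\eta=\db U+\beta^{0,1}=\beta^{0,1}-\db A\beta^{0,1}.
\]
Thus $\db\eta=\db\beta^{0,1}$, and Lemma~\ref{lem:bloch} gives $\|\eta\|_2\leqslant C\|\db\eta\|_1$. On the other hand, the $(0,2)$ part of the pullback of \eqref{eq:structure} is
\[
\db\eta=-(p^*\omega)^{0,1}\wedge\eta+T(p)(\eta,\eta),
\]
whence $\|\db\eta\|_1\leqslant C\eps\|\eta\|_2$. For small $\eps$, these two inequalities force $\eta=0$.

Statements (i) and (ii) follow from \eqref{eq:close}. For (iii), let $a\in W$, and work in the uniform chart centred at $f(a)$. The frame $p$ is then a matrix-valued function, and $p(a)$ is unitary. By \eqref{eq:close} and the bound on the Christoffel symbols, $p=p(a)+O(\eps)$ on $\mu_a(\BB_{1/2})$. Integrating $df=p\cdot p^*\theta$ gives
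\[
f(\mu_a(z))=\eps\,p(a)\big(\Phi(\mu_a(z))-\Phi(a)\big)+O(\eps^2)\qquad\text{for }|z|<1/2.
\]
On the sphere given by Lemma~\ref{lem:model}, this has length at least $c\eps/2$, so the image of that sphere is at distance at least $c\eps/3$ from $f(a)$. The connected set $W$ therefore lies inside the sphere. In particular $W$ is relatively compact, so $f\colon W\to V$ is proper. Its fibres are compact analytic subsets of $\BB$, and so are finite.
\end{proof}

\subsection{The direct image}\label{sub:direct}

Let $Y=\bigsqcup_{\nu\geqslant1}\BB$ be a countable union of balls. Let $f=\bigsqcup f_\nu\colon Y\to X$, where the $f_\nu$ are given by Theorem~\ref{thm:cover}, all for the same metric and the same small $\eps$. Put $\ell=m+n+1$.

\begin{definition}
For an open set $V\subset X$, let $\cQ(V)$ be the space of holomorphic maps $u\colon f^{-1}(V)\to H$ such that
\[
\int_{f^{-1}(L)}|u|^2\rho^{-2\ell}\,d\!\vol<\infty\qquad\text{for all compact }L\subset V.
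\]
\end{definition}

\begin{lemma}\label{lem:bundle}
The sheaf $\cQ$ is the sheaf of sections of a holomorphic Hilbert bundle $Q$.
\end{lemma}
\begin{proof}
We use Weil's interpolation formula to exhibit $\cQ$ locally as a direct summand of a trivial bundle. Let $V$ be as in Theorem~\ref{thm:cover}(iii), and use the uniform chart centred at one of its points. For each component $W$ of $f^{-1}(V)$, choose $a_W\in W$ and use $\mu_{a_W}$ as a chart. In these coordinates $W\subset\BB_{1/4}$, and $f$ is a bounded holomorphic map on $\BB_{1/2}$. The functions
\[
J(w)=\det df(w),\qquad\Delta(z,w)=\det\int_0^1df\big(w+t(z-w)\big)\,dt
\]
are bounded by $C$ for $z,w\in\BB_{1/3}$. We have $\Delta(w,w)=J(w)$. If $z\neq w$ and $f(z)=f(w)$, then $\Delta(z,w)=0$, since the matrix annihilates $z-w$.

Let $\cH_W$ be the space of square-integrable holomorphic maps $\BB_{1/3}\to H$, with its norm multiplied by $\rho(a_W)^{-\ell}$. Let $\cH_V$ be the Hilbert sum of the $\cH_W$. Define maps of sheaves
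\[
e\colon\OO(V\times\cH_V)\to\cQ|_V,\qquad\iota\colon\cQ|_V\to\OO(V\times\cH_V)
\]
by the formulas
\[
(e\xi)(z)=\xi(f(z))_W(z)\quad(z\in W),\qquad
(\iota u)(x)_W=\sum_{w\in W,\ f(w)=x}\frac{\Delta(\cdot,w)}{J(w)}\,u(w).
\]

We check that these are well defined. Let $L\subset L'$ be compact subsets of the domain of definition, with $L$ in the interior of $L'$. Evaluation at a point of $\BB_{1/4}$ is bounded on square-integrable holomorphic maps on $\BB_{1/3}$. With the mean value inequality on $X$, this gives
\[
\int_{f^{-1}(L)}|e\xi|^2\rho^{-2\ell}\,d\!\vol\leqslant C\sum_W\sup_L\|\xi_W\|^2\leqslant C_{L,L'}\int_{L'}\|\xi\|^2.
\]
The formula for $(\iota u)_W$ makes sense at regular values of the finite map $f|_W$. It is locally square-integrable, by the change of variables formula, and so it extends holomorphically across the critical values. The mean value inequality and the same change of variables give
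\[
\sup_L\|(\iota u)_W\|\leqslant C_{L,L'}\,\rho(a_W)^{-\ell}\int_{W\cap f^{-1}(L')}|u|\,|J|
\leqslant C_{L,L'}\Big(\int_{W\cap f^{-1}(L')}|u|^2\rho^{-2\ell}\,d\!\vol\Big)^{1/2}.
\]
The constants do not depend on $W$. So $\iota u$ is locally bounded in $\cH_V$ and has holomorphic components, and is thus holomorphic.

The properties of $\Delta$ show that $e\iota=\mathrm{id}$. For two such sets $V_1$ and $V_2$, the value of $\iota_2e_1\xi$ at $x$ depends only on $\xi(x)$: for each component, this is clear at regular values, and follows elsewhere by continuity. By the estimates above, $\iota_2e_1$ is multiplication by a locally bounded, strongly holomorphic, and hence norm-holomorphic, operator function $\Pi_{21}$. We have $\Pi_{32}\Pi_{21}=\Pi_{31}$. In particular, $\Pi_{11}$ is a holomorphic idempotent, and its image is a holomorphic Hilbert bundle on $V_1$ with sheaf of sections $\cQ|_{V_1}$. The $\Pi_{21}$ glue these bundles together.
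\end{proof}

\section{From Hilbert bundles to coherent sheaves}\label{sec:sheaves}

\subsection{Enough Hilbert bundles}

The next statement plays the role that Serre's theorem on global generation plays in projective geometry.

\begin{theorem}\label{thm:enough}
Let $E$ be a cohesive module on $X$ in degrees $\leqslant0$. Then there exist a holomorphic Hilbert bundle $Q$ and a closed morphism $\varphi\colon Q\to E$ of degree $0$ such that
\[
(\varphi_0,v_0)\colon Q\oplus E^{-1}\to E^0
\]
is fibrewise surjective.
\end{theorem}
\begin{proof}
Fix a small $\eps>0$, depending only on $n$.

\emph{Step 1: preparing $E$.} Say that $E$ lies in degrees $[a,0]$, with $a<0$. We may add to $E$ elementary modules in these degrees, since the conclusion survives projecting them away. By Kuiper's theorem, we can thus assume that $E^j=X\times H$ for $a\leqslant j\leqslant0$, so that $D=\db+\delta$ globally. Multiplying each $E^j$ by $\gamma^j$, for a positive smooth function $\gamma$, changes $v_0$ into $\gamma v_0$. So we can also assume that $\|v_0\|\leqslant\eps$ everywhere. Only now do we choose the metric, by applying Lemma~\ref{lem:metric} to the forms $dv_0,v_1,\ldots,v_n$.

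\emph{Step 2: closed sections on balls.} For $x\in X$, let $f_x\colon\BB\to X$ be given by Theorem~\ref{thm:cover}. In uniform charts, the derivatives of $f_x\circ\mu_a$ on $\BB_{1/2}$ are $O(\eps)$, by the Lipschitz bound and the Cauchy estimates. Hence $\|f_x^*\delta\|_2\leqslant C\eps\leqslant\eps_1$, and Lemma~\ref{lem:sections} gives a closed form $s_x$ for $f_x^*E$.

Choose a connected open neighbourhood $V_x$ of $x$ so small that the component $O_x$ of $f_x^{-1}(V_x)$ containing $0$ maps biholomorphically onto $V_x$, and that the leading term of $s_x$ is invertible on $O_x$. Countably many of the $V_x$ cover $X$. We index the corresponding data by $\nu\geqslant1$, and let $Q$ be the bundle associated to the $f_\nu$ in \S\ref{sub:direct}. Let $s$ be the form on $Y$ that equals $2^{-\nu}s_\nu$ on the $\nu$-th ball.

\emph{Step 3: summing over the sheets.} For a local section $u$ of $\cQ$, we want to define $\widetilde\varphi(u)=f_*(su)$. In the notation of the proof of Lemma~\ref{lem:bundle}, this means that $\widetilde\varphi\circ e=\sum_W\widetilde\varphi_W$, where, for $\xi\in\cH_V$ and a regular value $x$ of $f|_W$,
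\[
\widetilde\varphi_W(x)\,\xi=\sum_{w\in W,\ f(w)=x}\big(df(w)^{-1}\big)^*s(w)\,\xi_W(w).
\]
The minors of $df^{-1}$ are bounded by $C/|J|$. If $W$ lies in the $\nu$-th ball, then on $W$ we have $|s|\leqslant C2^{-\nu}\rho^{-m}$ and $|\xi_W|\leqslant C\rho^\ell\|\xi\|$. The change of variables formula therefore gives
\[
\int_V\|\widetilde\varphi_W\|\leqslant C\,2^{-\nu}\int_W\rho^{\ell-m}\,d\!\vol.
\]
The sets $W$ are disjoint, and $\rho^{\ell-m}\,d\!\vol=\rho^{n+1}\,d\!\vol$ is a constant multiple of Lebesgue measure on $\BB$. So the sum converges in $L^1$, for the operator norm. It depends only on the values of $e\xi$ on the fibre of $f$, and thus defines a global element $\widetilde\varphi$ of $\Hom(Q,E)$, of degree $0$, with locally integrable coefficients.

For constant $\xi$, the form $\widetilde\varphi_W\xi$ represents the direct image of the current $s\xi_W$ under the proper map $f|_W$, since the preimage of the set of critical values has measure zero. Direct image commutes with $\db$ and satisfies the projection formula. Hence
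\[
(\db+\delta)(\widetilde\varphi_W\xi)=(f|_W)_*\big((\db+f^*\delta)(s\xi_W)\big)=0,
\]
and so $D\widetilde\varphi=0$. By Lemma~\ref{lem:reg}, there is some $\psi$ such that $\varphi=\widetilde\varphi-D\psi$ is a smooth closed morphism.

\emph{Step 4: surjectivity.} Define a holomorphic bundle map $j\colon V_\nu\times H\to Q|_{V_\nu}$ by sending $h\in H$ to the function that equals $h$ on $O_\nu$ and vanishes on the rest of $f^{-1}(V_\nu)$. Then
\[
\widetilde\varphi j=2^{-\nu}\big((f_\nu|_{O_\nu})^{-1}\big)^*s_\nu
\]
is smooth, with invertible leading term. So $D(\psi j)=\widetilde\varphi j-\varphi j$ is smooth. By Lemma~\ref{lem:reg}, applied to $\psi j$ on $V_\nu$, it equals $D\chi$ for some \emph{smooth} $\chi$ of degree $-1$. Taking leading terms, we find that $\varphi_0j+v_0\chi_0$ is invertible on $V_\nu$. Since the $V_\nu$ cover $X$, this finishes the proof.
\end{proof}

\subsection{Strictification}

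A fibrewise exact bounded complex in $\Hilb(X)$ is contractible as a cohesive module, by Lemma~\ref{lem:trunc}(i). The inclusion of strict modules thus induces a triangulated functor $\Db(\Hilb(X))\to\Ho(X)$.

\begin{theorem}\label{thm:strict}
Every cohesive module in degrees $[a,b]$ is homotopy equivalent to a complex of holomorphic Hilbert bundles in degrees $[a,b]$. Further, the functor $\Db(\Hilb(X))\to\Ho(X)$ is an equivalence.
\end{theorem}
\begin{proof}
We prove the first claim by induction on $b-a$. The case $a=b$ is Remark~\ref{rem:KM}. Otherwise, shift so that $b=0$, and take $\varphi\colon Q\to E$ as in Theorem~\ref{thm:enough}. The cone of $\varphi$ lies in degrees $[a,0]$ and satisfies the hypothesis of Lemma~\ref{lem:trunc}(i). By induction, it is homotopy equivalent to a strict module $R$ in degrees $[a,-1]$. We obtain a distinguished triangle
\[
Q\to E\to R\to Q[1].
\]
The components of the last morphism are $(0,j+1)$-forms with values in $\Hom(R^j,Q)$, for $j\leqslant-1$. Only $j=-1$ can occur, and closedness says that this component is a holomorphic map $R^{-1}\to Q$ which vanishes on the image of $R^{-2}$. So $E$ is homotopy equivalent to the strict module $R^a\to\cdots\to R^{-1}\to Q$.

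For the second claim, it remains to prove full faithfulness. The bundles generate $\Db(\Hilb(X))$, so it suffices to show that
\[
F^q(Q,Q')\colon\Hom_{\Db(\Hilb(X))}(Q,Q'[q])\to\Hom_{\Ho(X)}(Q,Q'[q])
\]
is bijective for all bundles $Q$ and $Q'$ and all $q$. For $q<0$ both sides vanish, and for $q=0$ both consist of the holomorphic bundle maps.

Let $q>0$. We claim that any element $\xi$ of either side is killed by composition with some fibrewise surjection $Q''\to Q$. On the left, this holds in any exact category. On the right, apply Theorem~\ref{thm:enough} to $E=\Cone(\xi)[-1]$, which lies in degrees $\leqslant0$ and has $v_0=0$. The composite $Q''\to E\to Q$ is then holomorphic and fibrewise surjective, and it kills $\xi$.

Let $N$ be the kernel of such a surjection, and compare the long exact sequences associated to $N\to Q''\to Q$ on the two sides, assuming by induction that $F^{q-1}$ is bijective. If $\xi$ lies on the right, then it is the boundary of a class for $N$ in degree $q-1$, so it is in the image of $F^q$. If $\xi$ lies on the left, then it is likewise the boundary of a class $\xi'$. If moreover $F^q\xi=0$, then $F^{q-1}\xi'$ extends to $Q''$. So $\xi'$ does too, and $\xi=0$.
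\end{proof}

\begin{remark}
In particular, for a holomorphic vector bundle $V$ and $q\geqslant1$, every class in $\mathrm H^q(X,V)$ is the class of an exact sequence $0\to V\to Q_1\to\cdots\to Q_q\to\OO_X\to0$ of holomorphic Hilbert bundles.
\end{remark}

\subsection{The coherent case}

On a non-compact manifold, the number of local generators of a coherent sheaf can be unbounded, and then Theorem~\ref{thm:block} does not apply directly. We get around this by gluing. The device of adding elementary complexes, so as to turn an equivalence into an isomorphism, is the one used by Green \cite{Gre80}.

\begin{lemma}\label{lem:glue}
Let $\sF\in\Dcoh(X)$ have Tor-amplitude in $[a,b]$. Then $\sF\cong\cA(E)$ for some cohesive module $E$ in degrees $[a,b]$ whose fibres $(E_x,v_0)$ have finite-dimensional cohomology.
\end{lemma}
\begin{proof}
Choose a proper continuous function $t\colon X\to[0,\infty)$, and let $U_k=\{k-1<t<k+1\}$. These sets are relatively compact, so Theorem~\ref{thm:block} represents $\sF|_{U_k}$ by a cohesive module of finite rank. By the same theorem, this module is locally homotopy equivalent to a free resolution of $\sF$, so its fibres compute the derived fibres of $\sF$. By Lemma~\ref{lem:trunc}, we may take it to lie in degrees $[a,b]$.

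Let $U'$ be the union of the $U_k$ with $k$ even, and $U''$ the union of those with $k$ odd. Both unions are disjoint, so we obtain cohesive modules $E'$ on $U'$ and $E''$ on $U''$. On $U'\cap U''$, the identifications with $\sF$ are related by a homotopy equivalence $\varphi\colon E'\to E''$, again by Theorem~\ref{thm:block}.

The mapping cylinder of $\varphi$ is isomorphic to $E''\oplus\Cone(\mathrm{id}_{E'})$. Since $\Cone(\varphi)$ is contractible, the cylinder is also isomorphic to $E'\oplus\Cone(\varphi)$. Let $G$ be the sum of the modules $\El(X\times H)$, with $X\times H$ placed in each of the degrees $a-1,\ldots,b-1$. By Lemma~\ref{lem:trunc}(iii) and Kuiper's theorem, adding either of the two cones to $G$ does not change its isomorphism class. So $\varphi$ is induced by an isomorphism $E'\oplus G\cong E''\oplus G$ over $U'\cap U''$.

Glue the sheaves $\cA(E'\oplus G)$ and $\cA(E''\oplus G)$ along this isomorphism, and glue the underlying bundles along its leading term, to give bundles $E^j$. A partition of unity combines the two local identifications of the glued sheaf with $\cA(E)$ into a global one, since they agree modulo forms of positive degree. So $E$ is a cohesive module. The isomorphisms $\cA(E)\cong\sF$ over $U'$ and $U''$ agree on the overlap in the derived category, and so come from a global isomorphism, by the Mayer--Vietoris sequence. The fibres of $E$ have finite-dimensional cohomology, concentrated in $[a,b]$, and Lemma~\ref{lem:trunc}(ii) removes the term in degree $a-1$.
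\end{proof}

\begin{theorem}\label{thm:coherent}
For every complex manifold $X$, the functor
\[
\OO\colon\Db_{\mathrm{Fred}}(X)\to\Dcoh(X)
\]
is an equivalence. An object of Tor-amplitude in $[a,b]$ is represented by a Fredholm complex of holomorphic Hilbert bundles in degrees $[a,b]$.
\end{theorem}
\begin{proof}
Every object of $\Dcoh(X)$ has finite Tor-amplitude, since the local rings of $X$ have global dimension $n$. By Lemma~\ref{lem:glue} and Theorem~\ref{thm:strict}, it is represented by a strict module in the stated degrees. This module is Fredholm, because the leading term of a homotopy equivalence is a homotopy equivalence on each fibre.

Now let $R$ and $R'$ be Fredholm complexes. By Theorem~\ref{thm:strict}, the morphisms from $R$ to $R'$ in $\Db_{\mathrm{Fred}}(X)$ are given by the zeroth cohomology of the global sections of the complex of fine sheaves $\cA(\Hom(R,R'))$. It thus suffices to show that the natural map
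\[
\cA(\Hom(R,R'))\to\mathrm R\mathscr Hom_{\OO_X}\big(\cA(R),\cA(R')\big)
\]
is a quasi-isomorphism. This question is local, and invariant under homotopy equivalence. By Remark~\ref{rem:fredholm}, we may assume that $R$ and $R'$ are free of finite rank, and then the statement is the Dolbeault lemma.
\end{proof}

\begin{corollary}\label{cor:main}
Let $X$ be a complex manifold of dimension $n$, and $\sF$ a coherent analytic sheaf on $X$. Then there is a Fredholm complex $Q^{-n}\to\cdots\to Q^0$ of holomorphic Hilbert bundles on $X$, and an exact sequence
\[
0\to\OO(Q^{-n})\to\cdots\to\OO(Q^0)\to\sF\to0.
\]
In particular, every closed complex subspace of $X$ is the zero scheme of a holomorphic section of a Hilbert bundle.
\end{corollary}
\begin{proof}
A coherent sheaf has Tor-amplitude in $[-n,0]$, so the first claim follows from Theorem~\ref{thm:coherent}. If $\sF$ is an ideal sheaf, then its inclusion into $\OO_X$ is represented by a closed morphism $Q^\bullet\to\OO_X$ of cohesive modules, by Theorems~\ref{thm:coherent} and~\ref{thm:strict}. For degree reasons, this morphism is a holomorphic section of the dual of $Q^0$, and it maps $\OO(Q^0)$ onto $\sF$.
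\end{proof}

\begin{remark}
The length $n$ is optimal, as the structure sheaf of a point shows, and Voisin's example shows that infinite rank cannot be avoided. The smoothness of $X$ is essential to Section~\ref{sec:rolling}. We do not know whether every coherent sheaf on a singular complex space is a quotient of a holomorphic Hilbert bundle.
\end{remark}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{BSW23}

\bibitem[AH62]{AH62} M.~F. Atiyah and F.~Hirzebruch. Analytic cycles on complex manifolds. \emph{Topology} 1 (1962), 25--45.

\bibitem[BSW23]{BSW23} J.-M. Bismut, S.~Shen, and Z.~Wei. \emph{Coherent Sheaves, Superconnections, and Riemann--Roch--Grothendieck}. Progress in Mathematics 347, Birkhäuser, 2023. arXiv:2102.08129.

\bibitem[Blo10]{Blo10} J.~Block. Duality and equivalence of module categories in noncommutative geometry. In \emph{A Celebration of the Mathematical Legacy of Raoul Bott}, CRM Proc. Lecture Notes 50, 2010, 311--339.

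\bibitem[CHL21]{CHL21} J.~Chuang, J.~Holstein, and A.~Lazarev. Maurer--Cartan moduli and theorems of Riemann--Hilbert type. \emph{Appl. Categ. Structures} 29 (2021), 685--728.

\bibitem[CT73]{CT73} J.-M. Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. \emph{Comm. Math. Phys.} 34 (1973), 251--270.

\bibitem[dJLS]{dJLS} A.~J. de~Jong, M.~Lieblich, and M.~Shin. Locally free twisted sheaves of infinite rank. arXiv:2109.04444.

\bibitem[Eys18]{Eys18} P.~Eyssidieux. Orbifold Kähler groups related to arithmetic complex hyperbolic lattices. arXiv:1805.00767.

\bibitem[FS82]{FS82} J.~E. Fornæss and E.~L. Stout. Regular holomorphic images of balls. \emph{Ann. Inst. Fourier} 32 (1982), 23--36.

\bibitem[Gre80]{Gre80} H.~I. Green. \emph{Chern classes for coherent sheaves}. PhD thesis, University of Warwick, 1980.

\bibitem[Gro91]{Gro91} M.~Gromov. Kähler hyperbolicity and $L_2$-Hodge theory. \emph{J. Differential Geom.} 33 (1991), 263--292.

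\bibitem[Gro99]{Gro99} M.~Gromov. Topological invariants of dynamical systems and spaces of holomorphic maps, I. \emph{Math. Phys. Anal. Geom.} 2 (1999), 323--415.

\bibitem[HosI]{HosI} T.~Hosgood. Simplicial Chern--Weil theory for coherent analytic sheaves, part I. \emph{Bull. Soc. Math. France} 151 (2023), 127--170.

\bibitem[HosII]{HosII} T.~Hosgood. Simplicial Chern--Weil theory for coherent analytic sheaves, part II. arXiv preprint, 2020.

\bibitem[Kaz77]{Kaz77} D.~Kazhdan. Some applications of the Weil representation. \emph{J. Analyse Math.} 32 (1977), 235--248.

\bibitem[Kui65]{Kui65} N.~H. Kuiper. The homotopy type of the unitary group of Hilbert space. \emph{Topology} 3 (1965), 19--30.

\bibitem[Lei78]{Lei78} J.~Leiterer. Banach coherent analytic Fréchet sheaves. \emph{Math. Nachr.} 85 (1978), 91--109.

\bibitem[LP07]{LP07} L.~Lempert and I.~Patyi. Analytic sheaves in Banach spaces. \emph{Ann. Sci. École Norm. Sup.} 40 (2007), 453--486.

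\bibitem[LIP24]{LIP24} C.~Llosa Isenrich and P.~Py. Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices. \emph{Invent. Math.} 235 (2024), 233--254. arXiv:2204.05788.

\bibitem[Sch82]{Sch82} H.-W. Schuster. Locally free resolutions of coherent sheaves on surfaces. \emph{J. Reine Angew. Math.} 337 (1982), 159--165.

\bibitem[Seg70]{Seg70} G.~Segal. Fredholm complexes. \emph{Quart. J. Math. Oxford} 21 (1970), 385--402.

\bibitem[TT78]{TT78} D.~Toledo and Y.~L.~L. Tong. Duality and intersection theory in complex manifolds, I. \emph{Math. Ann.} 237 (1978), 41--77.

\bibitem[Voi02]{Voi02} C.~Voisin. A counterexample to the Hodge conjecture extended to Kähler varieties. \emph{Int. Math. Res. Not.} 2002, no.~20, 1057--1075.

\end{thebibliography}

\end{document}
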